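\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\renewcommand{\P}{\mathcal P}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Z}{\mathcal Z}
\newcommand{\sU}{\mathscr U}
\newcommand{\rL}{\mathrm L}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\MM}{\mathbb M}
\newcommand{\bx}{\mathbf x}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\semb}{\hookrightarrow_{\mathrm s}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
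\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Property (T) II$_1$ factors with prescribed embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Start with any separable II$_1$ factor $Q$ and any countable family of irreducible embeddings $Q\to Q^t$ that is closed under fusion. We construct a factor $M\supset Q$ with property (T) whose embeddings $M\to M^t$ are exactly the direct sums of extensions of the given ones. It follows that every admissible Jones index is attained by an irreducible subfactor of a property (T) factor, and we determine which sets are fundamental semigroups of such factors. We also construct ICC property (T) groups $G$ for which the endomorphism monoid of $\rL(G)$ is prescribed. For some of these, $\rL(G)$ has no nontrivial subfactor of finite index.
\end{abstract}

\section{Introduction}

A II$_1$ factor $M$ with property (T) in the sense of \cite{CJ85} has only countably many symmetries. Its outer automorphism group and its fundamental group are countable \cite{Co80}, and so is the set $\mathcal I_M$ of Jones indices \cite{Jo83} of its subfactors \cite{PP86,Po86}. All these invariants can be read off from the unital $*$-homomorphisms $\theta\colon M\to M^t$, $t>0$, which we call \emph{embeddings}. So can the \emph{fundamental semigroup} $\mathcal F_{\rm s}(M)$, the set of all $t$ for which an embedding exists. The countability theorems are proved by separability arguments, and they do not say which countable structures occur.

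The first property (T) factors whose embeddings could all be listed were found by Chifan, Ioana, Osin and Sun \cite{CIOS3}, among the von Neumann algebras of wreath-like products. Their embeddings are built from group homomorphisms and finite dimensional representations, so only integer values of $t$ and integer indices appear. The finite index bimodules of the property (T) lattice factors treated in \cite{OA26} are of a similar kind. Very recently, Suzuki \cite{Su26} found property (T) factors whose fundamental group contains a given rational number. To our knowledge, no property (T) factor was known to have an irreducible subfactor of non-integer index.

The purpose of this paper is to show that any countable system of irreducible embeddings which can occur for a II$_1$ factor is the complete system of irreducible embeddings of a factor with property (T). We use the language of bimodules. Up to unitary conjugacy, embeddings $Q\to Q^t$ are the same as $Q$-bimodules of right dimension $t$. We call such bimodules \emph{right finite}. Their left dimension may be infinite.

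\begin{defn}\label{fusion}
A \emph{fusion system} over a II$_1$ factor $Q$ is a countable set $\C$ of pairwise non-isomorphic, irreducible, right finite $Q$-bimodules such that $\rL^2(Q)\in\C$ and $X\otimes_QY$ is a direct sum of members of $\C$, for all $X,Y\in\C$. We write $\C^\oplus$ for the tensor category of all countable direct sums of members of $\C$.
\end{defn}

\begin{thm}\label{main}
Let $\C$ be a fusion system over a separable II$_1$ factor $Q$. Then $Q$ is contained in a II$_1$ factor $M$ with property (T) for which the following hold.
\begin{enumerate}
\item[(a)] For $X\in\C^\oplus$, the left action of $Q$ on $\widetilde X=X\otimes_Q\rL^2(M)$ extends to $M$, in such a way that $X\mapsto\widetilde X$ is a fully faithful unitary tensor functor from $\C^\oplus$ to $M$-bimodules.
\item[(b)] Every right finite $M$-bimodule is isomorphic to $\widetilde X$, for some $X\in\C^\oplus$.
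\end{enumerate}
\end{thm}

Note that $X$ and $\widetilde X$ have the same right dimension. Chifan, Drimbe and Ioana \cite{CDI23} proved that every separable II$_1$ factor is contained in a property (T) factor $M$. The case $\C=\{\rL^2(Q)\}$ shows that $M$ can be chosen so that its only embeddings $M\to M^t$ are the maps $a\mapsto a\otimes 1_n$, up to unitary conjugacy.

Our first application is a converse to the theorem of Pimsner and Popa.

\begin{cor}\label{cat}
Let $\mathcal D$ be a rigid C$^*$-tensor category with simple unit and countably many isomorphism classes of simple objects. Then $\mathcal D$ is equivalent to the category of all finite index bimodules of a II$_1$ factor with property (T).

In particular, for every countable subset of $\{4\cos^2(\pi/n)\mid n\geq3\}\cup[4,\infty)$, some property (T) factor has an irreducible subfactor of each index in that subset.
\end{cor}

The trivial category \cite{Va09}, representation categories of compact groups \cite{FV10} and fusion categories \cite{FR13} have been realized as bimodule categories before. Popa and Vaes \cite{PV22} prescribed the embeddings of II$_1$ factors in many cases. The factors in those papers are built from amalgamated free products or Bernoulli actions. The computations rest on deformations of the factor, and these deformations rule out property (T).

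Since Theorem \ref{main} also controls embeddings of infinite index, it determines the possible fundamental semigroups.

\begin{cor}\label{semigroup}
A set $\mathcal R\subset(0,\infty)$ equals $\mathcal F_{\rm s}(M)$ for some II$_1$ factor $M$ with property (T) if and only if either $\mathcal R=(0,\infty)$, or $\mathcal R$ is a countable subset of $[1,\infty)$ which contains $1$ and is closed under sums and products.
\end{cor}

When the fusion system comes from group endomorphisms, our factor is a group factor.

\begin{thm}\label{groups}
Let $\Lambda_0$ be a countable group and $\mathcal S$ a countable left cancellative monoid. There are an ICC property (T) group $G\supset\Lambda_0$ and an action $\alpha$ of $\mathcal S$ on $G$ by injective endomorphisms with the following property. If $\theta\colon\rL(G)\to\rL(G)^t$ is an embedding, then $t\in\NN$ and $\theta$ is unitarily conjugate to
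$$u_g\mapsto\operatorname{diag}(u_{\alpha_{s_1}(g)},\dots,u_{\alpha_{s_t}(g)}),$$
where $s_1,\dots,s_t\in\mathcal S$ are unique up to order. In particular, $\operatorname{End}(\rL(G))/\operatorname{Inn}(\rL(G))\cong\mathcal S$.

If $\mathcal S$ is trivial, then every finite index subfactor of $\rL(G)$ has the form $N\subset N\otimes\MM_n(\mathbb C)$, so that $\mathcal I_{\rL(G)}=\{n^2\mid n\in\NN\}\cup\{\infty\}$.
\end{thm}

This extends both the realization of countable groups as $\operatorname{Out}(\rL(G))$ in \cite{CIOS2} and the construction in \cite{CIOS3} of a property (T) group factor with only inner endomorphisms. The last assertion answers a question of Chifan and Lim \cite{CL25}. They had found property (T) groups for which the finite indices are exactly the positive integers.

It was conjectured in \cite{CIOS3} that $\mathcal F_{\rm s}(\rL(G))=\NN$ for all ICC property (T) groups $G$. This fails, for a simple reason (Proposition \ref{conj}). We do not settle the weaker prediction made there, that $\mathcal I_{\rL(G)}\subset\NN\cup\{\infty\}$: the factors in Corollary \ref{cat} are not claimed to be group factors. What the corollary shows is that integrality cannot follow from property (T) alone.

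Let us outline the proof of Theorem \ref{main}. The factor is a crossed product $M=P\rtimes\Gamma$, where $P\cong Q*\rL(\FF_\infty)$ and $\Gamma$ is a relatively hyperbolic property (T) group fixing $Q$. The bimodules in $\C$ are extended to $P$ through an amalgamated free product over an atomic algebra, an idea which goes back to \cite{Po93,PS03}. The main step is to make $\Gamma$ act on $P$, compatibly with $\C$, so that every element of a group generating $P$ is a product of three translates of one unitary. Property (T) then follows by bounded generation, as in \cite{Sha99}. Finding the action amounts to solving an infinite system of equations in which the unknowns occur on both sides. We solve it by ping-pong. Related uses of ping-pong are Delzant's free ideals in group rings \cite{De97} and the highly transitive actions of Hull and Osin \cite{HO16}. A second family of equations allows us to locate $\theta(P)$, and then to identify $\theta$, without any deformation of $M$.

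\section{Property (T) groups with few representations}\label{sec:groups}

In this section we construct the acting group, see Theorem \ref{Thm:Group}. All relatively hyperbolic groups below are finitely generated and torsion-free, with finitely many peripheral subgroups. A subgroup is \emph{parabolic} if it is conjugate into a peripheral subgroup, and \emph{non-elementary} if it is neither parabolic nor cyclic.

We use the following standard facts \cite{Bo12,Os06}. The peripheral subgroups form a malnormal family and the coned-off Cayley graph is hyperbolic. Every non-parabolic subgroup contains an element acting loxodromically on this graph, and such elements have cyclic centralizers. A non-elementary relatively hyperbolic group is ICC, its nontrivial normal subgroups are non-elementary, and it contains a copy of $\FF_2$ whose orbit map is a quasi-isometric embedding.

In the torsion-free case, non-elementary subgroups are suitable in the sense of \cite{Os10}, see \cite{AMO07}. So the next statement is a special case of \cite[Theorem 2.4]{Os10}.

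\begin{thm}[\cite{Os10}]\label{osin}
Let $H$ be a non-elementary subgroup of a relatively hyperbolic group $G$. There is an epimorphism $\eta\colon G\to\overline G$, injective on the peripheral subgroups, such that $\eta(H)=\overline G$ and $\overline G$ is torsion-free, non-elementary and hyperbolic relative to their images.
\end{thm}

For bi-exact groups we refer to \cite[Chapter 15]{BO08}. Amenable and hyperbolic groups are bi-exact, and so is $\ZZ\wr B$ whenever $B$ is.

\begin{thm}[\cite{Oy23}]\label{oya}
A finitely generated group which is hyperbolic relative to bi-exact subgroups is bi-exact.
\end{thm}

Let $N$ be a separable tracial von Neumann algebra. A \emph{representation of $\Lambda$ over $N$} is a homomorphism $\pi\colon\Lambda\to\sU(e\MM_n(N)e)$, where $e$ is a nonzero projection. The next lemma is the separability argument of Popa and Ozawa \cite{Po86,Oz04b}.

\begin{lem}\label{sep}
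Let $\Lambda$ have property (T) and let $\varepsilon>0$. Consider an uncountable family of representations $\pi_i\colon\Lambda\to\sU(e_i\MM_{n_i}(N)e_i)$ and elements $x_i\in\MM_{n_i}(N)$. Then there are $i\neq j$ such that $n_i=n_j$, the representations $\pi_i,\pi_j$ have a nonzero intertwiner, and
$$\|x_i-x_j\|_2\leq\varepsilon\|e_i\|_2,\qquad \sup_{g\in\Lambda}\|\pi_i(g)-\pi_j(g)\|_2\leq\varepsilon\|e_i\|_2.$$
\end{lem}

\begin{proof}
We may assume that $n_i$ is constant and that $\|e_i\|_2$ is bounded below. Fix a finite Kazhdan set containing $1$. By separability, there are $i\neq j$ for which $x_i,x_j$, as well as $\pi_i(g),\pi_j(g)$ for $g$ in this set, are as close as we wish. Then $e_ie_j$ is almost invariant under $\xi\mapsto\pi_i(g)\xi\pi_j(g)^*$, hence close to an invariant vector $\eta$. Thus $\pi_i(g)\approx\pi_i(g)\eta=\eta\pi_j(g)\approx\pi_j(g)$, uniformly in $g$.
\end{proof}

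\begin{lem}\label{norep}
Let $L$ be an infinite, finitely generated, torsion-free, bi-exact group and $N$ a separable tracial von Neumann algebra. There is a non-elementary, torsion-free, bi-exact group $\Gamma$ with property (T), hyperbolic relative to $L$ and a solvable subgroup $S$, such that every representation of $\Gamma$ over $N$ is trivial.
\end{lem}

\begin{proof}
We use the groups of P.~Hall \cite{Ha59}. Let $\lambda$ be a map from $\ZZ$ onto the set of primes. Let $S_\lambda$ be the group of affine maps of $\bigoplus_{n\in\ZZ}\mathbb Qe_n$ generated by the shift $a$, the diagonal map $b\colon e_n\mapsto\lambda(n)e_n$, and the translation $v$ by $e_0$. It is torsion-free and solvable. The elements $v_n=a^nva^{-n}$ satisfy $bv_nb^{-1}=v_n^{\lambda(n)}$.

Fix an infinite torsion-free hyperbolic group $K_0$ with property (T). The group $L*S_\lambda*K_0$ is hyperbolic relative to $L$ and $S_\lambda$. Apply Theorem \ref{osin} twice, first to $K_0$ and then to the normal closure of $v$. The resulting group $\Gamma_\lambda$ is a quotient of $K_0$ and is normally generated by $v$. It is bi-exact by Theorem \ref{oya}. For uncountably many $\lambda$, the elements $a,b,v\in\Gamma_\lambda$ are the images of the same three elements of $K_0$.

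Suppose that each of these groups $\Gamma_\lambda$ has a nontrivial representation over $N$. Cutting off the trivial part, we may assume that it has no invariant vectors. Lemma \ref{sep} gives $\lambda\neq\lambda'$ and a nontrivial representation $\pi$ of $K_0$ which factors through both $\Gamma_\lambda$ and $\Gamma_{\lambda'}$. If $\lambda(n)\neq\lambda'(n)$, then $\pi(v_n)^{\lambda(n)}=\pi(v_n)^{\lambda'(n)}$, so $\pi(v)$ has finite order. But $\pi(v)$ is conjugate to $\pi(v)^p$ for every prime $p$. Hence $\pi(v)=1$ and $\pi$ is trivial, a contradiction.
\end{proof}

We denote the hyperfinite II$_1$ factor by $R$.

\begin{thm}\label{Thm:Group}
Let $N$ be a separable II$_1$ factor. There are a non-elementary, torsion-free, bi-exact group $\Gamma$ with property (T), hyperbolic relative to a subgroup $L$ and a solvable subgroup $S$, and subgroups $K,F<L$ such that the following hold.
\begin{enumerate}
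\item[(a)] $K$ is infinite, has property (T), and has only trivial representations over $N$.
\item[(b)] $\Gamma$ has only trivial representations over $N\ovt\rL(L)\ovt R$. In particular, it has no proper subgroup of finite index, and its finite dimensional projective unitary representations are scalar.
\item[(c)] $F$ is free on generators $z,h_0,h_1,\dots$, the group $H=\langle K,F\rangle$ equals $K*F$, and $\langle z\rangle$ acts freely on $(\Gamma/H)\setminus\{H\}$.
\item[(d)] Every injective endomorphism of $\Gamma$ agrees on $F$ with an inner automorphism.
\end{enumerate}
\end{thm}

\begin{proof}
Let $K$ be the group given by Lemma \ref{norep} for $\ZZ$ and $N$. Let $B$ be the fundamental group of a closed hyperbolic $3$-manifold with trivial isometry group \cite{Ko88}. Put $L=K*(\ZZ\wr B)$, which is bi-exact by Theorem \ref{oya}. Let $\Gamma$ be given by Lemma \ref{norep} for $L$ and $N\ovt\rL(L)\ovt R$. Then (a) and (b) hold.

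By \cite[Theorem 6.14 and Proposition 4.33]{DGO17}, $B$ has a malnormal free subgroup $F_3=\langle z,a,b\rangle$ of rank three. Let $F=\langle z\rangle*F'$, where $F'=\langle h_0,h_1,\dots\rangle<\langle a,b\rangle$ has infinite rank. To prove (c), we use the following consequence of normal forms. If $A_i<G_i$, and an element of $A_1*A_2$ is conjugate into $G_1$ in $G_1*G_2$, then it is conjugate into $A_1$ in $A_1*A_2$.

Suppose that $g^{-1}z^kg\in H$, with $k\neq0$. Then $g\in L$ by malnormality. Changing $g$ within $gH$, we may assume that $g^{-1}z^kg\in F$. Each group in the chain $F_3<B<\ZZ\wr B<L$ is malnormal in the next, so $g\in F_3$. Changing $g$ within $gF$, we may assume that $g^{-1}z^kg\in\langle z\rangle$. Then $g\in\langle z\rangle$, which proves (c).

Whenever $\ZZ\wr B$ embeds in a relatively hyperbolic group, it is parabolic. Indeed, its base is abelian and not cyclic, hence parabolic, and the base is normal. Let $\delta$ be an injective endomorphism of $\Gamma$. We apply this remark to $\delta(\ZZ\wr B)$ inside $\Gamma$, then inside the free product $L$, and then inside $K$. Since $S$ and the peripheral subgroups of $K$ are amenable, we find that $\delta(\ZZ\wr B)\subset\ZZ\wr B$ after a conjugation.

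The induced map $B\to\ZZ\wr B\to B$ has abelian kernel, so it is injective. Its image has cohomological dimension three, hence finite index. By Mostow rigidity, the map is an inner automorphism. After another conjugation, $\delta|_B$ is therefore given by a $1$-cocycle $B\to\ZZ[B]$. As $B$ is one-ended, $\mathrm H^1(B,\ZZ[B])=0$. This proves (d).
\end{proof}

Let $o$ be the cone vertex fixed by $L$ in the coned-off Cayley graph of $\Gamma$, all of whose edges have length one. Put $\ell(g)=d(o,go)$. Then $\ell$ is symmetric, subadditive, and constant on the double cosets $LgL$.

\begin{lem}\label{tripod}
For every sequence $(r_n)$ of positive integers, there are distinct elements $a_{n,i}\in\Gamma$, where $n\in\NN$ and $i\in\{1,2,3\}$, with the following properties.
\begin{enumerate}
\item[(a)] For all $g\in\Gamma$ and $n\in\NN$, we have $\ell(ga_{n,i})\geq\ell(g)+r_n$ for at least two values of $i$.
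\item[(b)] Every $\gamma\in\Gamma$ has at most one expression $\gamma=ga_{n,i}$ with $\ell(\gamma)\geq\ell(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $(g|g')$ for the Gromov product of $go$ and $g'o$ at $o$. There is $\delta_0$ such that $(g|g'')\geq\min\{(g|g'),(g'|g'')\}-\delta_0$ for all $g,g',g''$. Let $a,b$ freely generate a subgroup with quasi-isometric orbit map, and put $a_j=a^jb^{k_j}a^{-j}$, where $k_j\geq1$. For $j<j'$, the longest common prefix of $a_j^{\pm1}$ and $a_{j'}^{\pm1}$ is $a^j$. By the Morse lemma, there is an increasing sequence $(C_j)$, independent of the exponents, such that
\begin{equation}\label{gromov}
(a_j^{\pm1}|a_{j'}^{\pm1})<C_j-\delta_0\qquad\text{for all }j<j'.
\end{equation}
Put $a_{n,i}=a_{3n+i}$, and choose the exponents so that $\ell(a_{n,i})\geq r_n+2C_{3n+3}$.

By \eqref{gromov}, $(g^{-1}|a_{n,i})\geq C_{3n+3}$ for at most one $i$. Since $\ell(ga_{n,i})=\ell(g)+\ell(a_{n,i})-2(g^{-1}|a_{n,i})$, we get (a). If $\gamma=ga_j$ and $\ell(\gamma)\geq\ell(g)$, then $(\gamma^{-1}|a_j^{-1})\geq\ell(a_j)/2\geq C_j$. By \eqref{gromov}, this holds for at most one $j$.
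\end{proof}

\section{Preliminaries on von Neumann algebras}\label{sec:prelim}

\subsection{Intertwining and tightness}

For tracial von Neumann algebras $A$ and $N$, we write $A\semb N$ if there is a nonzero normal $*$-homomorphism $A\to\MM_n(N)$ for some $n$.

\begin{thm}[{\cite[Theorem 2.1 and Corollary 2.3]{Po06}}]\label{popa}
Let $A\subset eNe$ and $P\subset N$ be von Neumann subalgebras of a separable tracial algebra $N$, and let $\mathcal G<\sU(A)$ generate $A$. The following are equivalent.
\begin{enumerate}
\item There are a normal $*$-homomorphism $\psi\colon A\to\MM_n(P)$ and a nonzero partial isometry $v\in e\MM_{1,n}(N)$ with $av=v\psi(a)$ for all $a\in A$.
\item No sequence $a_k\in\mathcal G$ satisfies $\|E_P(xa_ky)\|_2\to0$ for all $x,y\in N$.
\end{enumerate}
In this case we write $A\prec P$.
\end{thm}

Let $N=P\rtimes\Gamma$ be a tracial crossed product. Call a bounded subset of $N$ \emph{tight} if the Fourier series $\sum_gb_gu_g$ of its elements converge uniformly in $\|\cdot\|_2$. A product of two tight sets is tight, because truncating to a finite set $\Omega\subset\Gamma$ multiplies the operator norm by at most $|\Omega|$. If a tight group of unitaries generates $A$, then $A\prec P$ by Theorem \ref{popa}.

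\begin{lem}[{\cite[Lemma 2.5 and Proposition 2.6]{Va13}}]\label{tight}
For every von Neumann subalgebra $A\subset N$, there is a projection $r$ in the center of $A'\cap N$ such that the unit ball of $Ar$ is tight and either $r=1$ or $A(1-r)\nprec P$.
\end{lem}

\begin{lem}\label{corner}
Let $A\subset fNf$ and $N_0\subset eNe$ be von Neumann subalgebras of a tracial algebra $N$. If $v^*Av\subset N_0$ for a nonzero partial isometry $v\in fNe$, then $A\semb N_0$.
\end{lem}

\begin{proof}
The algebra $A_1$ generated by $A$ and $vv^*$ satisfies $v^*A_1v\subset N_0$. Since $A_1$ is finite, a nonzero central summand of $A_1$ embeds into a matrix algebra over $vv^*A_1vv^*\cong v^*A_1v$.
\end{proof}

\subsection{A relative solidity result}

We need a version of Ozawa's solidity theorem \cite{Oz04a} with an arbitrary coefficient algebra and without weak amenability. See \cite{DD25} for related results. As we could not find the required statement in the literature, we prove it.

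\begin{lem}\label{solid}
Let a bi-exact group $\Gamma$ act on a separable II$_1$ factor $P$, and put $N=P\rtimes\Gamma$. Let $A,B\subset eNe$ be commuting von Neumann subalgebras, where $B$ is generated by a unitary representation of a property (T) group $K$. If $A\nprec P$, then $B\semb P$.
\end{lem}

\begin{proof}
Let $\ell^\infty(\Gamma)$ act on $\rL^2(N)$ by $f(xu_g)=f(g)xu_g$, for $x\in P$. This action commutes with the left and right actions of $P$. Let $\mathcal H=e\rL^2(N)$. Choose $a_k\in\sU(A)$ with $\|E_P(xa_ky)\|_2\to0$ for all $x,y\in N$. Define a unital completely positive map $\Phi\colon\mathbb B(\rL^2(N))\to\mathbb B(\mathcal H)$ by $\Phi(T)=\lim_ka_kTa_k^*$, a weak limit along a free ultrafilter. We have $\|fa_k^*\xi\|\to0$ for all $f\in c_0(\Gamma)$ and $\xi\in\mathcal H$.

Let $\mathsf C_0$ be the C$^*$-algebra of all $f\in\ell^\infty(\Gamma)$ such that $f(s\,\cdot)-f\in c_0(\Gamma)$ for every $s\in\Gamma$. If $f\in\mathsf C_0$, then $\Phi([f,b])=0$ whenever $b\in N$ has a finite Fourier series. The same then holds for all $b\in N$, because
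$$|\langle\Phi([f,b])x,y\rangle|\leq2\|f\|\,\|b\|_2\,\|x\|\,\|y\|\qquad\text{for }x,y\in eN.$$
So $\Phi$ descends to $\mathsf C=\mathsf C_0/c_0(\Gamma)$, and $\Phi(\mathsf C)$ commutes with $B$ and with the right action of $P$.

Let $\widetilde{\mathcal H}=\mathsf C\otimes_\Phi\mathcal H$ be the Stinespring space, with the isometry $W\xi=1\otimes\xi$. By the last sentence, the left action of $B$ and the right action of $P$ lift to normal actions on the second leg of $\widetilde{\mathcal H}$. Put $(s\cdot f)(g)=f(gs)$. Since $a_k$ commutes with the right action of $N$, the formula $U_s(f\otimes\xi)=s\cdot f\otimes\xi u_s^*$ defines a unitary representation of $\Gamma$. Let $\B$ be the commutant of the right action of $P$ on $\widetilde{\mathcal H}$. This semifinite factor contains $B$ and $\mathsf C$, and is normalized by the $U_s$. Both $\mathsf C$ and the $U_s$ commute with $B$.

Bi-exactness says that the action of $\Gamma$ on $\mathsf C$ is amenable \cite[Section 15.2]{BO08}. So there is a net of finitely supported families $(f^i_s)_{s\in\Gamma}$ in $\mathsf C_+$ such that $\sum_s(f^i_s)^2=1$ and $\|\sum_s(g\cdot f^i_s-f^i_{gs})^2\|\to0$ for all $g\in\Gamma$. Let $\Theta\colon\B\to\B$ be a pointwise weak limit point of the unital completely positive maps
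$$T\mapsto\sum_sf^i_s\,U_sTU_s^*\,f^i_s.$$
Then $\Theta$ is $B$-bimodular, and its range commutes with every $U_g$. Hence $W^*\Theta(T)W$ commutes with the right action of $N$, that is, it lies in $eNe$. Composing with the trace, we get a $B$-central state on $\B$.

By Day's convexity argument and the Powers--St\o rmer inequality, the conjugation representation of $K$ on $\rL^2(\B)$ has almost invariant vectors. By property (T), it has a nonzero invariant vector. Thus $B$ commutes with a nonzero finite projection $r\in\B$. Since $r\B r$ is an amplification of $P$, we are done.
\end{proof}

\subsection{Free extensions of a fusion system}\label{sec:free}

Fix a fusion system $\C$ over $Q$. Let $\Z$ be the direct sum of countably infinitely many copies of each member of $\C$, and let $\Q$ be the commutant of the right action of $Q$ on $\Z$. This is a II$_\infty$ factor, whose trace $\Tr$ measures right dimension. We regard $Q$ as a unital subalgebra of $\Q$ through its left action. The algebra $D=Q'\cap\Q$ is atomic and its minimal projections have finite trace. Let $E\colon\Q\to D$ be the trace preserving conditional expectation. Let $p\in D$ be the projection onto one copy of $\rL^2(Q)$, and let $\hat1$ be the trace vector of that copy. Then $p\Q p=Qp$. Define
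$$\P=\Q*_D\big(D\ovt\rL(\FF_\infty)\big).$$
We still write $E$ for the expectation of $\P$ onto $D$, and $\Tr$ for the trace $\Tr\circ E$.

Let $\Q\subset\B\subset\P$ be a von Neumann subalgebra, and let $(x_j)_{j\in J}$ be unitaries in $D'\cap\P$. A product $b_0x_{j_1}^{\varepsilon_1}b_1\cdots x_{j_k}^{\varepsilon_k}b_k$, with $k\geq1$, $b_i\in\B$ and $\varepsilon_i=\pm1$, is \emph{reduced} if $E(b_i)=0$ whenever $b_i$ stands between two mutually inverse letters. We call the family \emph{free over $\B$} if $E$ vanishes on all reduced products. Equivalently, together with $\B$ it generates $\B*_D(D\ovt\rL(\FF_J))$ in the canonical way. A \emph{free basis} is a family which is free over $\Q$ and generates $\P$ together with $\Q$.

The following operations preserve both freeness over $\B$ and the algebra generated with $\B$.
\begin{enumerate}
\item[(N1)] Applying an automorphism of $\FF_J$.
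\item[(N2)] Replacing each $x_j$ by $c_jx_jc_j'$, where $c_j,c_j'\in\sU(D'\cap\B)$.
\end{enumerate}
For (N2), note that $E(cbc^*)=E(b)$ when $c\in\sU(D'\cap\B)$, so reduced products stay reduced.

A family which is free over $\Q$ gives a decomposition of the $\rL^2$-space of the algebra that it generates with $\Q$:
\begin{equation}\label{words}
\bigoplus_{\mathbf w}\mathcal H_{\mathbf w},\qquad\mathcal H_{\mathbf w}=\mathcal L_0\otimes_D\mathcal L_1\otimes_D\cdots\otimes_D\mathcal L_k.
\end{equation}
Here $\mathbf w=x_{j_1}^{\varepsilon_1}\cdots x_{j_k}^{\varepsilon_k}$ runs over all words, reduced or not. The space $\mathcal L_i$ is $\rL^2(\Q)\ominus\rL^2(D)$ if it stands between mutually inverse letters, and is $\rL^2(\Q)$ otherwise. Since $D$ is atomic, $\mathcal L\otimes_D\mathcal L'=\bigoplus_d\mathcal Ld\otimes d\mathcal L'$, where $d$ runs over representatives of the minimal projections of $D$. So $\mathcal H_{\mathbf w}$ is a subspace of the ordinary tensor product of the $\mathcal L_i$.

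\begin{lem}\label{freeprod}
\begin{enumerate}
\item[(a)] The inclusion $Qp\subset p\P p$ is isomorphic to $Q\subset Q*\rL(\FF_\infty)$.
\item[(b)] Let $\alpha,\beta$ be normal $*$-homomorphisms from a diffuse von Neumann algebra into finite corners of $\Q$. If $b\in\alpha(1)\P\beta(1)$ satisfies $\alpha(a)b=b\beta(a)$ for all $a$, then $b\in\Q$.
\item[(c)] If $Q$ is nonamenable and McDuff, then every embedding of $Q$ into a finite corner of $\P$ is unitarily conjugate to an embedding into $\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Generate $\rL(\FF_\infty)$ by a free circular family. Then $\P$ is generated by $\Q$ and a $\Q$-valued circular system with covariance $E$. In other words, $\P$ is Shlyakhtenko's algebra \cite{Sh99} associated with $\mathcal K\oplus\overline{\mathcal K}$, where $\mathcal K=(\rL^2(\Q)\otimes_D\rL^2(\Q))^{\oplus\infty}$. Since $\Q$ is a factor, $p\P p$ is the algebra associated in the same way with the $Q$-bimodule $p\mathcal Kp$. This bimodule is an infinite multiple of the coarse one, so the algebra is $Q*\rL(\FF_\infty)$.

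(b) By \eqref{words}, $\rL^2(\P)\ominus\rL^2(\Q)$ is contained in a multiple of the coarse $\Q$-bimodule. If $b-E_\Q(b)\neq0$, we would get a nonzero Hilbert--Schmidt intertwiner between two normal representations of a diffuse algebra.

(c) Let $\psi$ be the embedding and write $Q\cong Q\ovt R$. By \cite[Theorem A]{Va14}, the normalizer of a diffuse amenable subalgebra in a corner of $\MM_n(Q)*_{\MM_n(\mathbb C)}\MM_n(\rL(\FF_\infty))$ is either amenable or intertwines into one of the two sides. Apply this to $\psi(R)$, whose normalizer contains $\psi(Q)$. As $\rL(\FF_\infty)$ is solid \cite{Oz04a}, we get $\psi(Q)\prec Q$. So there are $\psi'\colon Q\to\Q$ and a nonzero partial isometry $v\in\P$ with $\psi(q)v=v\psi'(q)$. By (b), $v^*v\in\Q$, and hence $v^*\psi(Q)v\subset\Q$. The same holds after cutting $\psi$ by any nonzero projection in its commutant. By maximality, $\psi$ is a direct sum of embeddings conjugate into $\Q$. Since $\Q$ is a II$_\infty$ factor, these can be placed in orthogonal corners.
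\end{proof}

We now encode the tensor structure of $\C$. Fix a $Q$-bimodular unitary $V\colon\Z\otimes_Q\Z\to\Z$, and put $\rho(b)=V(b\otimes1)V^*$ for $b\in\Q$. Then $\rho$ is a normal unital endomorphism of $\Q$ which fixes $Q$ pointwise, so $\rho(D)\subset D$.

For $b$ in a finite corner of $\Q$, the element $E(b)$ lies in the weakly closed convex hull of $\{qbq^*\mid q\in\sU(Q)\}$. So $\rho(E(b))$ lies both in $D$ and in the corresponding hull for $\rho(b)$, on which $E$ is constant. Thus $E\rho=\rho E$. It follows that $\rho(\Q)$ and $\rho(D)\ovt\rL(\FF_\infty)$ are free with amalgamation over $\rho(D)$. Hence $\rho$ extends to a normal endomorphism of $\P$ which is the identity on $\rL(\FF_\infty)$.

Define an isometry $w\in D$ by $w\xi=V(\hat1\otimes\xi)$, so that $ww^*=\rho(p)$. Put
$$P=\{a\in D'\cap\P\mid\rho(a)=a\},\qquad\kappa(b)=w^*\rho(b)w\quad(b\in\P).$$
The von Neumann algebra $P$ contains $Q$ and $\rL(\FF_\infty)$.

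\begin{lem}\label{kappa}
The map $a\mapsto ap$ is an isomorphism of $P$ onto $p\P p$. For all $b\in\P$, we have $\kappa(b)\in P$ and $\kappa(b)p=pbp$.
\end{lem}

\begin{proof}
Since $\kappa(b)=\kappa(pbp)$, and $\kappa(ap)=a$ for $a\in P$, it suffices to prove the second sentence. Note that an identity $d\rho^i(b)=\rho^j(b)d$, with $d\in D$, holds for all $b\in\P$ as soon as it holds for all $b\in\Q$. We use this three times.

For $d\in D$, the element $d'=V(1\otimes d)V^*\in D$ commutes with $\rho(\P)$, and $d'w=wd$. Hence $\kappa(b)$ commutes with $D$. The unitary $A=V(V\otimes1)(1\otimes V)^*V^*\in D$ satisfies $A\rho(b)=\rho^2(b)A$ and $Aw=\rho(w)$. Hence $\rho(\kappa(b))=w^*A^*\rho^2(b)Aw=\kappa(b)$. Finally, the isometry $w'\in D$ given by $w'\xi=V(\xi\otimes\hat1)$ satisfies $\rho(b)w'=w'b$ and $w'p=wp$. Hence $\kappa(b)p=w^*\rho(pbp)w'p=w^*w'pbp=pbp$.
\end{proof}

Call an automorphism of $\P$ \emph{admissible} if it fixes $\Q$ pointwise and commutes with $\rho$. Such an automorphism preserves $\Tr$ and $P$, and commutes with $\kappa$. A bijection between two free bases contained in $P$ extends to an admissible automorphism. If $\B$ is generated by $\Q$ and a subset of $P$, then $\rho(\B)\subset\B$, and so $\kappa(\B)\subset\B$.

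\section{Construction of the factors}\label{sec:construction}

Let $Q$ and $\C$ be as in Theorem \ref{main}. We may replace $Q$ by $Q\ovt\rL(\FF_2)\ovt R$ and each $X\in\C$ by $X\otimes\rL^2(\rL(\FF_2)\ovt R)$. So from now on \emph{we assume that $Q$ is nonamenable and McDuff}. We keep the notation of Section \ref{sec:free}. We take $\Gamma,L,S,K,F,H$ from Theorem \ref{Thm:Group}, applied to $N=P$.

\subsection{A system of equations}

Fix a countable group $U_0<\sU(Q)$ with the following property.
\begin{enumerate}
\item[(W)] $U_0$ generates $Q$, and its conjugation representation on $\rL^2(\Q)\ominus\rL^2(D)$ is weakly mixing.
\end{enumerate}
Any dense subgroup will do. Indeed, for each $m$, the copies of $\mathrm{SU}(n)$ with $n>m$ have dense union in $\sU(Q)$. So $\sU(Q)$ acts trivially on any finite dimensional invariant subspace, and $Q$-central vectors lie in $\rL^2(D)$.

Write $H=\langle h_0\rangle*H_1$, where $H_1=K*\langle z,h_1,h_2,\dots\rangle$. Fix an epimorphism $\chi=(\chi_n)_n\colon H_1\to\bigoplus_{n\in\NN}U_0$ which is trivial on $K$ and on $z$.

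Let $\mathcal V$ be the set of formal variables $X_g$ and $Y_{n,g}$, where $g\in\Gamma$ and $n\in\NN$. The group $\Gamma$ acts on $\mathcal V$ by left multiplication on the subscript $g$. An \emph{assignment} is a map $\bx\colon\mathcal V\to\sU(P)$. We write its values as $x_g$ and $y_{n,g}$, and we put $\bx^\gamma(\nu)=\bx(\gamma\nu)$.

A \emph{term} is a function $T$ from assignments to $\sU(P)$ with three properties:
\begin{itemize}
\item it depends on finitely many variables;
\item $T(\bx)$ lies in the von Neumann algebra generated by $\Q$ and the values of those variables;
\item $T(\alpha\circ\bx)=\alpha(T(\bx))$ for every admissible automorphism $\alpha$.
\end{itemize}
Terms form a group. Fix a countable subgroup $\mathcal T$ with the following property.
\begin{enumerate}
\item[(G)] If $\Q$ and the values of $\bx$ generate $\P$, then $\{T(\bx)\mid T\in\mathcal T\}$ generates $P$.
\end{enumerate}
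By Lemma \ref{kappa}, one can take the group generated by the terms $\exp(i\kappa(f+f^*))$. Here $f$ runs over the noncommutative $*$-polynomials in the variables with coefficients in a countable weakly dense $\mathbb Q[i]$-$*$-subalgebra of $\Q$.

List $\mathcal T$ as $T_1,T_3,T_5,\dots$, with repetitions, so that $T_n$ involves no variable $Y_{m,g}$ with $m\geq n$. Fix $q_0\in U_0\setminus\{1\}$ and a parameter $\omega\in\{0,1\}^\NN$. Let $T_{2n}$ be the constant term $q_0^{\omega_n}$. Recursively choose integers $r_n\geq n$ such that
\begin{equation}\label{rn}
r_n>\ell(g)\ \text{ if $X_g$ occurs in $T_n$},\qquad r_n>\ell(g)+r_m\ \text{ if $Y_{m,g}$ occurs in $T_n$}.
\end{equation}
Let $a_{n,i}$ be given by Lemma \ref{tripod}. These choices do not depend on $\omega$. An assignment is a \emph{solution} if, for all $n\in\NN$, $g\in\Gamma$ and $h\in H_1$,
\begin{gather}
x_{ga_{n,1}}\,x_{ga_{n,2}}\,x_{ga_{n,3}}=T_n(\bx^g),\label{E1}\\
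y_{n,gh}=y_{n,g}\,\chi_n(h),\qquad y_{n,gh_0}=y_{n,g}\,T_n(\bx^g).\label{E2}
\end{gather}
If $\bx$ is a solution, then so are $\bx^\gamma$ and $\alpha\circ\bx$, for all $\gamma\in\Gamma$ and all admissible $\alpha$.

\begin{thm}\label{action}
There are an action $\sigma$ of $\Gamma$ on $\P$ by admissible automorphisms and unitaries $x,y_n,c_n\in P$ such that the following hold.
\begin{enumerate}
\item[(a)] The set $\{c_1,c_3,c_5,\dots\}$ is a group generating $P$, and $c_{2n}=q_0^{\omega_n}$.
\item[(b)] $c_n=\sigma_{a_{n,1}}(x)\sigma_{a_{n,2}}(x)\sigma_{a_{n,3}}(x)$, and $\sigma_g(x)\neq x$ for $g\neq1$.
\item[(c)] $\sigma_{h_0}(y_n)=y_nc_n$, and $\sigma_h(y_n)=y_n\chi_n(h)$ for $h\in H_1$.
\item[(d)] The family $(y_n)$ is free over $\Q$. If $\mathcal Y$ is the algebra it generates with $\Q$, then every $\sigma_z$-invariant vector of $\rL^2(\P)$ lies in $\rL^2(\mathcal Y)$.
\item[(e)] For $\xi\in\rL^2(\P)\ominus\rL^2(\Q)$, we have $\langle\sigma_g(\xi),b\xi b'\rangle\to0$ as $\ell(g)\to\infty$, uniformly for $b,b'$ in the unit ball of $\Q$.
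\end{enumerate}
\end{thm}

\begin{proof}
We partition $\mathcal V$ into \emph{blocks} of three types. Each block gets a height, and the equations are distributed among the blocks.
\begin{enumerate}
\item The sets $O(n,g)=\{X_{ga_{n,i}}\mid\ell(ga_{n,i})\geq\ell(g)+r_n\}$. By Lemma \ref{tripod}, they are pairwise disjoint and have two or three elements. The height is $\ell(g)+r_n$, and the equation is \eqref{E1} for the pair $(n,g)$.
\item The sets $\{Y_{n,g'}\mid g'\in gH\}$. The height is $\ell(g)+r_n$, which is well defined because $H<L$. The equations are \eqref{E2} for the pairs $(n,g')$ with $g'\in gH$.
\item The remaining singletons $\{X_g\}$. The height is $\ell(g)$, and there are no equations.
\end{enumerate}
The height of $X_g$ is always at most $\ell(g)$. Together with \eqref{rn}, this shows that \emph{the equations of a block involve only variables of that block and variables of strictly smaller height}. Moreover, the terms $T_n(\bx^g)$ in these equations involve only variables of strictly smaller height.

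A \emph{transversal} is a set $J\subset\mathcal V$ which omits exactly one variable from each block of type 1, contains exactly one variable from each block of type 2, and contains all blocks of type 3. Let $\mathcal V_k$ be the set of variables of height at most $k$.

\begin{claim}\label{solve}
Every map from a transversal $J$ to $\sU(P)$ extends uniquely to a solution. Its values on $\mathcal V_k$ lie in the algebra generated by $\Q$ and its values on $J\cap\mathcal V_k$.
\end{claim}

\begin{proof}[Proof of Claim \ref{solve}]
We use induction on the height. In a block of type 1, equation \eqref{E1} determines the omitted variable. In a block of type 2, the unitaries $T_n(\bx^{g'})$ are already known. Since $H=\langle h_0\rangle*H_1$, the edges $(g',g'h_0)$ join the cosets of $H_1$ in $gH$ into a tree. Since $\chi_n$ is a homomorphism, the equations \eqref{E2} therefore have exactly one solution with a given value at one point.
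\end{proof}

\begin{claim}\label{indep}
If a solution restricts to a free basis on one transversal, then it does so on every transversal.
\end{claim}

\begin{proof}[Proof of Claim \ref{indep}]
Let $\bx|_J$ be a free basis, and let $J'$ be another transversal. Let $\P_k$ be generated by $\Q$ and $\bx(\mathcal V_k)$, with $\P_{-1}=\Q$. By Claim \ref{solve}, the values of the variables of height $k$ in $J$ are free over $\P_{k-1}$ and generate $\P_k$ together with it. It suffices to prove the same for $J'$. We check, block by block, that one passes from $J$ to $J'$ by the operations (N1) and (N2) over $\P_{k-1}$.

In a block of type 2, any two values differ by right multiplication by an element of $\sU(P\cap\P_{k-1})$. In a block of type 1 with two elements, each value has the form $cx^{-1}c'$, where $x$ is the other value and $c,c'\in\sU(P\cap\P_{k-1})$. In a block with three elements, we multiply the third value on the right by $T_n(\bx^g)^*\in\sU(P\cap\P_{k-1})$. The equation then reads $x'x''x'''=1$, and any two pairs among $x',x'',x'''$ are related by an automorphism of $\FF_2$.
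\end{proof}

\begin{claim}\label{common}
For every $\gamma\in\Gamma$, there is a transversal $J_\gamma$ such that $\gamma^{-1}J_\gamma$ is also a transversal.
\end{claim}

\begin{proof}[Proof of Claim \ref{common}]
Both $O(n,g)$ and $\gamma O(n,\gamma^{-1}g)$ contain at least two of the three variables $X_{ga_{n,i}}$, so they intersect. For each $(n,g)$, omit a variable in the intersection. The choice in the blocks of type 2 is arbitrary, because $\Gamma$ permutes these blocks.
\end{proof}

Index the canonical generators of $\rL(\FF_\infty)$ by a transversal $J$, and let $\bx$ be the solution extending them. By Claims \ref{indep} and \ref{common}, the solution $\bx^\gamma$ is a free basis on $\gamma^{-1}J_\gamma$, and hence on $J$. So there is an admissible automorphism $\sigma_\gamma$ such that $\sigma_\gamma\circ\bx=\bx^\gamma$ on $J$. By uniqueness in Claim \ref{solve}, this equality holds on all of $\mathcal V$. Therefore $\sigma$ is an action.

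Put $x=x_1$, $y_n=y_{n,1}$ and $c_n=T_n(\bx)$. The variable $X_1$ forms a block of type 3, so $J_\gamma$ contains both $X_1$ and $X_\gamma$. Hence $\sigma_\gamma(x)\neq x$ for $\gamma\neq1$. The rest of (a), (b) and (c) follows from (G), \eqref{E1} and \eqref{E2}.

Since $z\in L$, we have $zO(n,g)=O(n,zg)$. Using also Theorem \ref{Thm:Group}(c), we can choose a transversal which is the union of $\{Y_{n,1}\mid n\in\NN\}$ and of free $\langle z\rangle$-orbits. In the corresponding decomposition \eqref{words}, $\sigma_z$ permutes the spaces $\mathcal H_{\mathbf w}$. The orbit of $\mathbf w$ is infinite unless $\mathbf w$ is a word in the $y_n^{\pm1}$. This proves (d).

Since $r_n\to\infty$, the function $\ell$ is bounded on the subscripts of the variables in $\mathcal V_k$. Hence $\mathcal V_k\cap\gamma\mathcal V_k=\emptyset$ when $\ell(\gamma)$ is large. Apply Claim \ref{solve} to $J_\gamma$ and to $\gamma^{-1}J_\gamma$. It shows that $\P_k$ is generated by $\Q$ and $\bx(J_\gamma\cap\mathcal V_k)$, and that $\sigma_\gamma(\P_k)$ is generated by $\Q$ and $\bx(J_\gamma\cap\gamma\mathcal V_k)$. These are disjoint parts of one free basis. So the $\Q$-bimodule $\rL^2(\P_k)\ominus\rL^2(\Q)$ is orthogonal to its image under $\sigma_\gamma$. Since $\bigcup_k\rL^2(\P_k)$ is dense, (e) follows.
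\end{proof}

\subsection{Property (T) and the tensor functor}

Put $M=P\rtimes_\sigma\Gamma\subset\M=\P\rtimes_\sigma\Gamma$. Then $M$ commutes with $D$, and $Mp=p\M p$. We extend $\rho$ to $\M$ by $\rho(u_g)=u_g$, so that $\rho$ is the identity on $M$.

\begin{prop}\label{functor}
$M$ is a II$_1$ factor with property (T), and it satisfies Theorem \ref{main}(a).
\end{prop}

\begin{proof}
Let $\sum_gb_gu_g\in P'\cap\M$ be supported under a finite projection of $D$. Each $b_g$ commutes with $Q$, so $b_g\in D$ by Lemma \ref{freeprod}(b). Then $b_g(\sigma_g(x)-x)=0$. Since $P$ is a factor commuting with $D$, Theorem \ref{action}(b) gives $b_g=0$ for $g\neq1$. Thus
\begin{equation}\label{commutant}
P'\cap\M=M'\cap\M=D,
\end{equation}
and $M$ is a factor.

Let $\xi$ be a unit vector in an $M$-bimodule. If $\xi$ almost commutes with $x$ and with a Kazhdan set of $\Gamma$, then $\|[x,\xi]\|\leq\varepsilon$ and $\|[u_g,\xi]\|\leq\varepsilon$ for all $g\in\Gamma$, where $\varepsilon=1/20$. By Theorem \ref{action}(b), $\|[c_n,\xi]\|\leq9\varepsilon$ for all $n$. By Theorem \ref{action}(a), the projection $\xi'$ of $\xi$ onto the $P$-central vectors is within $9\varepsilon$ of $\xi$. As $\Gamma$ normalizes $P$, we still have $\|[u_g,\xi']\|\leq\varepsilon$ for all $g$. Averaging $\xi'$ over $\Gamma$ gives a nonzero $M$-central vector. So $M$ has property (T).

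Identify $\Z$ with $\rL^2(\Q)p$. Multiplication then identifies $\widetilde\Z=\Z\otimes_Q\rL^2(M)$ with $\rL^2(\M)p$, and the commutant of the right action of $M$ is $\M$. Let $M\subset\M$ act on the left. By \eqref{commutant}, the $M$-bimodular maps of $\widetilde\Z$ are exactly the maps $d\otimes1$ with $d\in D$. Every $X\in\C^\oplus$ embeds into $\Z$. So we get a left action of $M$ on each $\widetilde X$, independent of the embedding, and $X\mapsto\widetilde X$ is fully faithful.

The canonical unitaries $\widetilde X\otimes_M\widetilde Y=X\otimes_Q\widetilde Y\to\widetilde{X\otimes_QY}$ are natural, associative and right $M$-linear. It remains to check left $M$-linearity, and we may assume that $X=Y=\Z$. After composing with $V\otimes1$, the canonical unitary is given by
$$b\otimes\eta\mapsto\rho(b)w\eta\qquad(b\in\Q p,\ \eta\in\widetilde\Z).$$
Since $M$ is fixed by $\rho$ and commutes with $w$, the same formula holds for $b\in\Q pM$, and then for all $b\in\M p$ by density. This map is left $M$-linear.
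\end{proof}

\begin{lem}\label{generic}
For all but countably many $\omega$, we have $M\not\semb Q\ovt\rL(\Gamma)$.
\end{lem}

\begin{proof}
Suppose that embeddings $\theta_\omega$ exist for uncountably many $\omega$, and put $e_\omega=\theta_\omega(1)$. Apply Lemma \ref{sep} to the representations $g\mapsto\theta_\omega(u_g)$ and the elements $\theta_\omega(x)$. By Theorem \ref{action}(a),(b), we get $\omega\neq\omega'$ such that $\|e_\omega-e_{\omega'}\|_2\leq\varepsilon\|e_\omega\|_2$ and
$$\|\theta_\omega(q_0^{\omega_n})-\theta_{\omega'}(q_0^{\omega'_n})\|_2\leq9\varepsilon\|e_\omega\|_2\qquad\text{for all }n.$$
Taking $n$ with $\omega_n\neq\omega_n'$, we find $(1-\varepsilon)\|q_0-1\|_2\leq10\varepsilon$. This is false for small $\varepsilon$.
\end{proof}

From now on, $\omega$ is chosen as in Lemma \ref{generic}.

\section{Rigidity for embeddings}\label{sec:rigidity}

Every nonzero right finite $M$-bimodule has the form $f\rL^2(\M)p$, where $f\in\Q$ is a finite projection and the left action is given by a unital $*$-homomorphism $M\to f\M f$. The next theorem says that such a bimodule contains $\widetilde X$ for some $X\in\C$. By maximality, it is then a direct sum of such bimodules. So the theorem completes the proof of Theorem \ref{main}.

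\begin{thm}\label{rigembed}
Let $f\in\Q$ be a nonzero finite projection and $\theta\colon M\to f\M f$ a unital $*$-homomorphism. There is a nonzero partial isometry $v\in f\M$ such that $v^*v\in D$ and $\theta(a)v=va$ for all $a\in M$.
\end{thm}

\begin{proof}
Note that $f\M f=f\P f\rtimes\Gamma$ is a tracial crossed product. We divide the proof into four claims.

\begin{claim}\label{locate}
$\theta(P)\prec f\P f$.
\end{claim}

\begin{proof}[Proof of Claim \ref{locate}]
Let $A$ be the image under $\theta$ of the fixed point algebra $P^K$. It commutes with $\theta(\rL(K))$. Let $r$ be the projection given by Lemma \ref{tight}. If $r\neq f$, then Lemma \ref{solid}, applied to $A(f-r)$ and $\theta(\rL(K))(f-r)$, gives $\rL(K)\semb P$. This contradicts Theorem \ref{Thm:Group}(a). So the unit ball of $A$ is tight.

By Theorem \ref{action}(c), $y_n\in P^K$ and $c_n=y_n^*u_{h_0}y_nu_{h_0}^*$. Hence $\{\theta(c_n)\mid n\in\NN\}$ is tight. This set contains a group generating $\theta(P)$.
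\end{proof}

Call $(\psi,v)$ an \emph{intertwining pair} if the following hold:
\begin{itemize}
\item $\psi\colon P\to e\P e$ is a unital $*$-homomorphism, for a finite projection $e\in\Q$, with $\psi(Q)\subset\Q$;
\item $v\in f\M e$ is a nonzero partial isometry with $\theta(a)v=v\psi(a)$ for all $a\in P$.
\end{itemize}
Such pairs exist by Claim \ref{locate} and Lemma \ref{freeprod}(c). Given one, write $v^*\theta(u_g)v=\sum_kb_{g,k}u_k$. Then
\begin{equation}\label{fourier}
\psi(\sigma_g(a))\,b_{g,k}=b_{g,k}\,\sigma_k(\psi(a))\qquad\text{for all }a\in P.
\end{equation}
Taking $a\in Q$ and using Lemma \ref{freeprod}(b), we see that $b_{g,k}\in e\Q e$.

\begin{claim}\label{irred}
There is an intertwining pair with $\psi(P)\not\subset\Q$ and $\psi(P)'\cap e\P e=\mathbb Ce$.
\end{claim}

\begin{proof}[Proof of Claim \ref{irred}]
No intertwining pair has $\psi(P)\subset\Q$. Otherwise $v^*\theta(M)v\subset\Q\ovt\rL(\Gamma)$, which contradicts Lemmas \ref{corner} and \ref{generic}.

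Take any pair and put $C=\psi(P)'\cap e\P e$. By Lemma \ref{freeprod}(b), $C\subset\Q$. If $e'\in C$ is a projection with $ve'\neq0$, then $\psi(\cdot)e'$ and the polar part of $ve'$ form another intertwining pair. Let $e_0$ be the unit of the diffuse summand of $C$. Then $\psi(P)e_0\subset\Q$, again by Lemma \ref{freeprod}(b), and so $ve_0=0$. We can therefore take $e'$ to be a minimal projection of $C$.
\end{proof}

Fix a pair as in Claim \ref{irred}.

\begin{claim}\label{delta}
We have $v^*v=e$, and there is an injective endomorphism $\delta$ of $\Gamma$ such that $\theta(u_g)v=vu_{\delta(g)}$ and $\psi\circ\sigma_g=\sigma_{\delta(g)}\circ\psi$ for all $g\in\Gamma$.
\end{claim}

\begin{proof}[Proof of Claim \ref{delta}]
Let $\Delta<\Gamma\times\Gamma$ be the subgroup of all $(g,k)$ such that $\psi\circ\sigma_g=\Ad(u)\circ\sigma_k\circ\psi$ for some $u\in\sU(e\Q e)$. By \eqref{fourier} and the irreducibility of $\psi$, each $b_{g,k}$ is a multiple of a unitary of $e\Q e$. So $b_{g,k}=0$ unless $(g,k)\in\Delta$. Let $\Gamma_1$ and $\Gamma_2$ be the two coordinate projections of $\Delta$.

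If $g\notin\Gamma_1$, then $v^*\theta(u_g)v=0$. So the projections $\theta(u_g)vv^*\theta(u_g)^*$ are pairwise orthogonal as $g$ runs over representatives of $\Gamma/\Gamma_1$. Since $\Tr(f)<\infty$, the group $\Gamma_1$ has finite index. By Theorem \ref{Thm:Group}(b), $\Gamma_1=\Gamma$.

Next, consider the normal subgroup $\Sigma=\{k\mid(1,k)\in\Delta\}$ of $\Gamma_2$. Choose $a\in P$ with $\xi=\psi(a)-E_\Q(\psi(a))\neq0$. For $k\in\Sigma$, we have $\sigma_k(\xi)=u^*\xi u$ for some $u\in\sU(e\Q e)$. By Theorem \ref{action}(e), $\ell$ is bounded on $\Sigma$, so $\Sigma$ is parabolic. Suppose that $\Sigma\neq\{1\}$. By malnormality, $\Gamma_2$ is conjugate into $L$ or into $S$. But $v^*\theta(\rL(\Gamma))v\subset\Q\ovt\rL(\Gamma_2)$, and $\rL(S)$ embeds into $R$. Lemma \ref{corner} then gives $\rL(\Gamma)\semb P\ovt\rL(L)\ovt R$, contradicting Theorem \ref{Thm:Group}(b). Hence $\Sigma=\{1\}$.

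Thus $\Delta$ is the graph of an endomorphism $\delta$. We get unitaries $w_g\in e\Q e$, unique up to scalars, with $\psi\circ\sigma_g=\Ad(w_gu_{\delta(g)})\circ\psi$. Looking at Fourier coefficients, we also see that $\Sigma=\{1\}$ implies $\psi(P)'\cap e\M e=\mathbb Ce$. In particular, $v^*v=e$. The space
$$\mathcal E=\{b\in f\M e\mid\theta(a)b=b\psi(a)\text{ for all }a\in P\}$$
is then a Hilbert space, with inner product given by $b_2^*b_1=\langle b_1,b_2\rangle e$. Its dimension is at most $\Tr(f)/\Tr(e)$. The maps $b\mapsto\theta(u_g)b(w_gu_{\delta(g)})^*$ form a projective unitary representation of $\Gamma$ on $\mathcal E$, so they are scalars by Theorem \ref{Thm:Group}(b). After rescaling $w_g$, we get $\theta(u_g)v=vw_gu_{\delta(g)}$.

Now $g\mapsto w_g$ is a representation of $\Gamma$ over $Q$, so $w_g=e$ by Theorem \ref{Thm:Group}(b). Finally, $a\mapsto v^*\theta(a)v$ is a nonzero $*$-homomorphism on the factor $M$. It is therefore injective, and so is $\delta$.
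\end{proof}

Replacing $(\psi,v)$ by $(\sigma_k^{-1}\circ\psi,vu_k)$ conjugates $\delta$ by $k$. By Theorem \ref{Thm:Group}(d), we may thus assume that
\begin{equation}\label{equiv}
\psi\circ\sigma_h=\sigma_h\circ\psi\qquad\text{for all }h\in F.
\end{equation}

\begin{claim}\label{final}
After conjugating $\psi$ by a partial isometry of $\Q$, we have $e\in D$ and $\psi(a)=ae$ for all $a\in P$.
\end{claim}

\begin{proof}[Proof of Claim \ref{final}]
Fix $n$ and put $\xi=\psi(y_n)$. By \eqref{equiv}, $\xi$ is $\sigma_z$-invariant. So $\xi\in\rL^2(\mathcal Y)$ by Theorem \ref{action}(d). The group $\langle h_1,h_2,\dots\rangle$ acts on $\mathcal Y$ through its quotient $\bigoplus_mU_0$, where $q=(q_m)$ sends $y_m$ to $y_mq_m$. Call this automorphism $\beta_q$. By \eqref{equiv}, $\xi$ is invariant under the unitary representation
\begin{equation}\label{rep}
\eta\mapsto\beta_q(\eta)\psi(q_n)^*\qquad\text{on }\rL^2(\mathcal Y)e.
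\end{equation}

Decompose $\rL^2(\mathcal Y)$ as in \eqref{words}. Each $\mathcal H_{\mathbf w}e$ is invariant, and on it the representation is contained in a tensor product of representations on the spaces $\mathcal L_i$. A letter $y_m$ acts on the space to its right, by left multiplication by $q_m$. A letter $y_m^{-1}$ acts on the space to its left, by right multiplication by $q_m^*$. In addition, $\psi(q_n)^*$ acts on the last space $\mathcal L_ke$.

Suppose that some letter acts on $\mathcal L_i$, with $i<k$. Then one copy of $U_0$ acts on $\mathcal L_i$ by left multiplication, by right multiplication, or by conjugation. In the last case, $\mathcal L_i=\rL^2(\Q)\ominus\rL^2(D)$. All three representations are weakly mixing, by (W) and because $Q$ is diffuse. So $\mathcal H_{\mathbf w}e$ has no invariant vectors.

The only remaining words are the empty word and the single letters $y_m$. For the empty word, and for $y_m$ with $m\neq n$, the $n$-th copy of $U_0$ acts only by right multiplication through $\psi$. So again there are no invariant vectors. We conclude that $\xi\in\mathcal H_{y_n}$, and more precisely that
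\begin{equation}\label{linear}
\xi\in\rL^2(\Q)\otimes_D\mathcal J,\qquad\text{where }\mathcal J=\{\eta\in\rL^2(\Q)e\mid q\eta=\eta\psi(q)\text{ for all }q\in Q\}.
\end{equation}

Since $\xi^*\xi=e$, the right supports of the elements of $\mathcal J$ have supremum $e$. Consider $e\Z$ as a $Q$-bimodule with left action $\psi$. Taking polar parts of elements of $\mathcal J$, we see that it is spanned by subbimodules which embed into $\Z$. Hence it belongs to $\C^\oplus$, and so it embeds into $\Z$. This embedding is a partial isometry in $\Q$. Conjugating $\psi$ by it, and changing $v$ accordingly, does not affect Claim \ref{delta} or \eqref{equiv}. We may therefore assume that $e\in D$ and that $\psi(q)=qe$ for all $q\in Q$.

Now $\mathcal J=\rL^2(D)e$. So \eqref{linear} gives $\psi(y_n)=b_ny_n$ with $b_n\in\Q$, for every $n$. As $y_n$ commutes with $e$, we have $b_n^*b_n=e$. By \eqref{equiv} and Theorem \ref{action}(c),
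$$\psi(c_n)=\psi(y_n)^*\sigma_{h_0}(\psi(y_n))=y_n^*b_n^*b_ny_nc_n=c_ne.$$
Since the $c_n$ generate $P$, the claim follows.
\end{proof}

By Claims \ref{delta} and \ref{final}, $\sigma_g(x)e=\sigma_{\delta(g)}(x)e$ for all $g\in\Gamma$. Theorem \ref{action}(b) gives $\delta=\mathrm{id}$. Hence $\theta(a)v=va$ for all $a\in M$.
\end{proof}

\begin{rem}
The same four claims apply to an embedding of the factor with parameter $\omega$ into an amplification of the factor with parameter $\omega'$. The last computation then gives $q_0^{\omega_n}=q_0^{\omega'_n}$ for all $n$. So Theorem \ref{main} holds for a continuum of factors, none of which embeds into an amplification of another.
\end{rem}

\section{Computations of invariants}\label{sec:invariants}

\begin{proof}[Proof of Corollary \ref{cat}]
By \cite{BHP12}, $\mathcal D$ is equivalent to a full tensor subcategory of the finite index bimodules of $Q=\rL(\FF_\infty)$. Its simple objects form a fusion system. Let $M$ be given by Theorem \ref{main}. A fully faithful unitary tensor functor preserves conjugates and intrinsic dimensions. So for simple $X$, the bimodule $\widetilde X$ is irreducible of index $d(X)^2$. A finite index $M$-bimodule is a finite sum of irreducible ones, and each of these is some $\widetilde X$ by Theorem \ref{main}(b). This proves the first assertion.

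For the second, let $\mathcal D$ be the restricted Deligne product of the Temperley--Lieb--Jones categories with loop parameters $\sqrt r$, where $r$ runs over the given set. It has a simple object of each dimension $\sqrt r$. This object gives an irreducible inclusion $M\subset M^t$ of index $r$. Amplifying by $1/t$, we get a subfactor of $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{semigroup}]
The set $\mathcal F_{\rm s}(M)$ contains $1$ and is closed under products and convergent sums. If it contains some $t<1$, it is therefore all of $(0,\infty)$. Otherwise, every right finite bimodule is a finite sum of irreducible ones. When $M$ has property (T), two embeddings which are close on a Kazhdan set have a nonzero intertwiner. By separability, there are then only countably many irreducible right finite bimodules \cite{Po86}. So the condition is necessary.

Conversely, a trace scaling flow on $R\ovt\mathbb B(\ell^2)$ gives invertible $R$-bimodules $X_r$ of right dimension $r$, with $X_r\otimes_RX_s\cong X_{rs}$. If $\mathcal R$ is countable, apply Theorem \ref{main} to $\{X_r\mid r\in\mathcal R\}$. If $\mathcal R=(0,\infty)$, apply it to $\{X_{2^{-n}}\mid n\geq0\}$.
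\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Let $\Lambda=\FF_{\mathcal S\times\{1,2\}}\times(\Lambda_0*\FF_2)\times S_\infty$ and $Q=\rL(\Lambda)$. This is a nonamenable McDuff factor. Let $\alpha_s$ be the injective endomorphism of $\Lambda$ which sends the generator $(s',i)$ to $(ss',i)$ and fixes the other two factors. Let $X_s$ be $\rL^2(Q)$ with the left action twisted by $\alpha_s$. Then $X_s\otimes_QX_{s'}=X_{s's}$.

Suppose that the set $\{\alpha_s(\lambda)\gamma\alpha_{s'}(\lambda)^{-1}\mid\lambda\in\Lambda\}$ is finite. Then $\gamma$ conjugates a nontrivial power of $(s',i)$ to the same power of $(s,i)$, for $i=1,2$. Since the other two factors are ICC, it follows that $s=s'$ and $\gamma=1$. Hence $\C=\{X_s\mid s\in\mathcal S\}$ is a fusion system, and $U_0=\Lambda$ satisfies (W).

We have $\Q=Qp\ovt\mathbb B(\ell^2(\mathcal S\times\NN))$ and $D=\ell^\infty(\mathcal S)\ovt\mathbb B(\ell^2(\NN))$. So every $a\in P$ is a diagonal matrix over $p\P p$. Its entries are $\alpha_s(a)p$, where $\alpha_s(a)=\kappa(v_s^*av_s)$ and $v_s$ is the matrix unit from $(1,1)$ to $(s,1)$. This extends $\alpha_s$ to an endomorphism of $P$ which commutes with all admissible automorphisms. Let $\mathcal T$ be generated by the constants in $\Lambda$ and the terms $\bx\mapsto\alpha_s(\bx(\nu))$, for $s\in\mathcal S$ and $\nu\in\mathcal V$. It satisfies (G). We carry out Sections \ref{sec:construction} and \ref{sec:rigidity} with these choices of $U_0$ and $\mathcal T$.

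Extend $\alpha_s$ to $M$ by $\alpha_s(u_g)=u_g$ for $g\in\Gamma$. Then $\widetilde X_s$ is $\rL^2(M)$ with the left action twisted by $\alpha_s$. The canonical unitary $\widetilde X_s\otimes_M\widetilde X_{s'}\to\widetilde X_{s's}$ is bimodular and sends $1\otimes1$ to $1$. So $\alpha_{s'}\alpha_s=\alpha_{s's}$ on $M$.

Let $\bx$ and $J$ be as in the proof of Theorem \ref{action}. Let $G_0$ be the group generated by $\Lambda$ and the unitaries $\alpha_s(\bx(\nu))$, for $s\in\mathcal S$ and $\nu\in J$. For $\lambda\in\Lambda$, we have $E(v_s\lambda v_{s'}^*)=0$ unless $s=s'$ and $\lambda=1$. Since $\bx|_J$ is a free basis, it follows that $G_0=\Lambda*\FF_{\mathcal S\times J}$ and that its nontrivial elements have trace zero. Thus $P=\rL(G_0)$.

The group $G_0$ is invariant under every $\alpha_s$. By the induction in Claim \ref{solve}, it therefore contains all the values of $\bx$. Hence it is $\sigma$-invariant, and $M=\rL(G)$ for $G=G_0\rtimes\Gamma$. Since $M$ is a factor with property (T), the group $G$ is ICC and has property (T) \cite{CJ85}. The description of the embeddings is now given by Proposition \ref{functor} and Theorem \ref{rigembed}.

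Finally, let $\mathcal S$ be trivial. Let $N\subset M$ have finite index, with basic construction $M_1$. Then $\rL^2(M_1)$ is a multiple of the trivial $M$-bimodule, so $M_1=M\otimes\MM_n(\mathbb C)$ for some $n$. Hence $[M:N]=n^2$ and $N'\cap M\cong\MM_n(\mathbb C)$, which forces $M=N\otimes\MM_n(\mathbb C)$.
\end{proof}

We end with the counterexample announced in the introduction. It does not use Theorem \ref{main}.

\begin{prop}\label{conj}
There is a finitely presented ICC property (T) group $G$ with $\mathcal F_{\rm s}(\rL(G))=(0,\infty)$.
\end{prop}

\begin{proof}
Let $U$ be a finitely presented torsion-free group which contains every such group \cite{Ch14}. Let $K_0$ be as in the proof of Lemma \ref{norep}. Applying Theorem \ref{osin} to $K_0<U*K_0$ gives a torsion-free ICC property (T) group $G$ which is hyperbolic relative to $U$, hence finitely presented. Then $G\times G$ embeds into $U$, and so into $G$. Cutting $\rL(G)\otimes1$ by projections of $1\otimes\rL(G)$ shows that $(0,1]\subset\mathcal F_{\rm s}(\rL(G))$. Direct sums give all other values.
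\end{proof}

\end{document}
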